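# A Ratner theorem for the absolute period foliation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the closure of every leaf of the absolute period foliation in every stratum of abelian differentials. Either the leaf is a closed algebraic variety, or it is dense in the fixed-area locus of a $\mathrm{GL}_2^+(\mathbb R)$-invariant subvariety, or it is dense in a component of the part of such a locus where the periods lie in a given copy of $\mathbb R+i\mathbb Z$.

## 1. Introduction

A stratum of holomorphic one-forms $(X,\omega)$ carries the *absolute period foliation*, also called the Rel foliation. Its leaves are obtained by moving the zeros of $\omega$ while fixing its integrals over closed loops.

The periods that occur in a stratum are known: see [BJJP, LF1] for absolute periods and [LF2, CF] for relative periods. Le Fils's proofs use the classification of orbit closures of $\mathrm{Sp}(2g,\mathbb Z)$ on period vectors, which Kapovich [Ka] derived from Ratner's theorem. The corresponding problem inside the stratum is to classify the closures of the leaves. The best previous results are the following.

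- Calsamiglia, Deroin and Francaviglia [CDF], building on McMullen [Mc], classified leaf closures in the principal stratum. Winsor [Wi2] gave another proof.
- Ergodicity, and hence density of almost every leaf, is the subject of [Mc, CDF, Ha, Wi1, CW]. Hooper and Weiss [HW] found explicit dense leaves.
- Ygouf [Yg] proved that in a rank one invariant subvariety the leaves are all closed or all dense.
- Winsor [Wi3] classified leaf closures *outside a proper algebraic subvariety*, for $g\ge3$, in connected strata and in the nonhyperelliptic component of $\mathcal H(g-1,g-1)$ with $g$ even. He deferred the other components, and stated the complete classification as a goal.

We treat all leaves in all strata. An *invariant subvariety* is the closure $\mathcal N$ of a $\mathrm{GL}_2^+(\mathbb R)$-orbit, and $\mathcal N_1$ is its area one locus. The Jacobians of the surfaces in $\mathcal N$ have a distinguished factor (§2). We call $\mathcal N$ *isotrivial* if this factor is constant along the leaves in $\mathcal N$.

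**Theorem A.** *Let $L$ be any leaf of area one in any stratum. Let $\Lambda\subset\mathbb C$ be the closure of its group of absolute periods, and let $\mathcal N$ be the smallest invariant subvariety containing $L$. Exactly one of the following holds.*

1. *$L$ is a closed algebraic subvariety.*
2. *$\Lambda=\mathbb C$ and $\overline L=\mathcal N_1$.*
3. *After applying an element of $\mathrm{SL}_2(\mathbb R)$, we have $\Lambda=\mathbb R+i\mathbb Z$, and $\overline L$ is a component of the set of forms in $\mathcal N_1$ whose absolute periods lie in $\Lambda$.*

*The first case occurs if and only if $\mathcal N$ is isotrivial.*

In case 3, a component means the image of a connected component in the normalization of $\mathcal N$. In particular every leaf closure is a properly immersed real-analytic suborbifold.

**Theorem B.** *The same holds for the absolute period foliation of every invariant subvariety whose space of Rel directions is defined over $\mathbb Q$.*

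This includes all arithmetic invariant subvarieties, and so all strata of quadratic differentials, through their holonomy double covers.

**Corollary C.** *Let $\mathcal C$ be any component of a stratum of genus at least three with at least two zeros. Outside a finite union of proper invariant subvarieties, every leaf with nondiscrete periods is in case 2 or 3 with $\mathcal N=\mathcal C$.*

Proper subvarieties do occur. Double covers of forms in $\mathcal H(1,1)$, branched at both zeros, give leaves in $\mathcal H(3,3)$ that are neither closed nor dense. Double covers of forms in $\mathcal H(2)$, branched at the zero and one other point, give closed leaves in $\mathcal H(5,1)$ whose periods can be dense. Like [EMM], our theorem does not list the invariant subvarieties, and its proof needs no such list.

**Method.** From Winsor [Wi3] we take the idea of realizing a large abelian group of unipotent transformations as holonomy of the foliation. The difficulty is to produce this group in an unknown subvariety, where explicit surgeries are unavailable. In §3, a maximum principle shows that non-isotriviality is visible on a cylinder decomposition. In §5, we pinch cylinders until the distinguished factor of the Jacobian leaves only an elliptic curve. Rational leaves in this boundary are algebraic, and a theorem of Corvaja and Zannier on elliptic logarithms supplies the holonomy. Section 6 converts holonomy into density.

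## 2. Setting and reduction to a local statement

We label the zeros. This replaces the stratum by a finite cover, from which the theorems descend. Quotients are orbifolds, and algebraic statements about them can be checked after adding a level structure.

Let $\Sigma$ be the topological surface and $Z$ the set of zeros. Write $\langle u,w\rangle=\int u\wedge w$. The period map $\mathrm{Per}$ from the marked stratum to $H^1(\Sigma,Z;\mathbb C)$ is a local biholomorphism. We use the following results.

**(F1)** [EM, EMM, Fi2]. There are countably many invariant subvarieties, they are algebraic, and every closed invariant set is a finite union of them. Each $\mathcal N$ is the image of a connected component $\widetilde{\mathcal N}$ of $\mathrm{Per}^{-1}(T_{\mathbb C})$, for a real subspace $T$. If $G$ is the stabilizer of $\widetilde{\mathcal N}$ in the mapping class group, then $\widetilde{\mathcal N}/G$ is the normalization of $\mathcal N$.

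**(F2)** [AEM, Wr1, Fi1]. The image $W$ of $T$ in $H^1(\Sigma;\mathbb R)$ is symplectic, of dimension $2r$, and its field of definition $k$ is a totally real number field. The Galois conjugates of $W$ are pairwise orthogonal sub-variations of Hodge structure. Their direct sum $\mathcal W$ is rational. In particular, $W$ contains a nonzero rational vector only if $k=\mathbb Q$.

**(F3)** [Fi3, Corollary 1.7]. The image of $G$ is Zariski dense in $\mathrm{Sp}(W)$.

**(F4)** [CZ, Theorem 2.1]. Let $\sigma$ be a non-torsion algebraic section of a non-isotrivial elliptic scheme over a smooth complex algebraic curve. Then some loop acts trivially on the periods and nontrivially on the elliptic logarithm of $\sigma$.

By restriction to a general curve, (F4) holds over any smooth connected quasi-projective base.

The integer $r$ is the *rank*, and $\mathcal W$ defines the distinguished factor of the Jacobian. The *Rel space* is $R=\ker(T\to W)$. The absolute period map $p:\widetilde{\mathcal N}\to W_{\mathbb C}$ is a submersion. The leaves are the components of its fibers, and their images in $\mathcal N$. **From now on $R$ is defined over $\mathbb Q$.** We work in the normalization and still call it $\mathcal N$.

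Let $\mathcal D$ be the space of pairs consisting of a polarized Hodge structure on $\mathcal W$ and a nonzero class of type $(1,0)$. Let $\mathcal D_q$ be the subset where this class equals $q$. Let $\Gamma_{\mathbb Z}$ be the symplectic group of the lattice $\mathcal W\cap H^1(\Sigma;\mathbb Z)$. Then $\mathcal Y=\Gamma_{\mathbb Z}\backslash\mathcal D$ is a moduli space of abelian varieties with a one-form, and the natural map $\Psi:\mathcal N\to\mathcal Y$ is algebraic. Isotriviality means that $\Psi$ is constant on leaves. It is automatic if $k=\mathbb Q$ and $r=1$.

We identify $\mathrm{Sym}^2W$ with $\mathfrak{sp}(W)$ by $v^2(w)=\langle w,v\rangle v$. A product of two subspaces of $W$ means the span of the products in $\mathrm{Sym}^2W$. The symbol $\perp$ refers to the symplectic form on $W$. If $A$ is isotropic, any two elements of $\mathrm{Sym}^2A$ compose to zero, so $\exp s=1+s$ there.

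For $q\in W_{\mathbb C}$ of positive area, let $\Pi(q)$ be the plane spanned by $\mathrm{Re}\,q$ and $\mathrm{Im}\,q$, and let $\Pi_0(q)$ be the span of its rational vectors. The closure of the periods is $\mathbb C$, a copy of $\mathbb R+i\mathbb Z$, or a lattice, according as $\dim\Pi_0(q)$ is $0$, $1$ or $2$. Let $\mathcal O(q)$ be the orbit of $q$ under the subgroup of $\mathrm{Sp}(W)$ fixing $\Pi_0(q)$ pointwise.

A point is *generic* if its $\mathrm{GL}_2^+(\mathbb R)$-orbit is dense in $\mathcal N$.

**Theorem 2.1.** *Suppose $\mathcal N$ is not isotrivial. Let $x\in\widetilde{\mathcal N}$ be generic, and let $F\subset\widetilde{\mathcal N}$ be the preimage of the closure of its leaf in $\mathcal N$. Then $F$ contains a neighborhood of $x$ in $p^{-1}(\mathcal O(p(x)))$.*

*Proof of Theorems A and B, assuming Theorem 2.1.* Each invariant subvariety either contains $L$ or meets it in a proper analytic subset. By countability, some $x\in L$ lies only in those that contain $L$. Its orbit closure is $\mathcal N$. The Rel space of $\mathcal N$ contains the directions of $L$ and is no larger than the ambient Rel space. So it is rational, and $L$ is a leaf of $\mathcal N$.

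If $\mathcal N$ is isotrivial, its leaves are the components of the fibers of $\Psi$. They are closed and algebraic.

Otherwise put $q=p(x)$ and $\mathcal O=\mathcal O(q)$. The periods do not form a lattice, since that would give $k=\mathbb Q$ and $r=1$. If $\Pi_0(q)=0$, then $\mathcal O$ is the area one hypersurface. If $\dim\Pi_0(q)=1$, then $k=\mathbb Q$ and $r\ge2$. We may then assume $\Lambda=\mathbb R+i\mathbb Z$, so that
$$\mathcal O=\{w+i\,\mathrm{Im}\,q:\ w\in W,\ \langle w,\mathrm{Im}\,q\rangle=1\}.$$
Let $C$ be the component of $p^{-1}(\mathcal O)$ through $x$. Its image in $\mathcal N$ is the set described in case 2 or 3. This image is closed, because integral classes form a discrete set. It remains to prove $C\subset F$.

Call $y\in C$ *good* if its leaf contains a generic point and $\Pi_0(p(y))=\Pi_0(q)$. If the first condition fails, the leaf lies in a proper invariant subvariety with the same Rel space, hence of smaller rank. Then $p(y)\in W'_{\mathbb C}$ for one of countably many real subspaces $W'$ of dimension at most $2r-2$. If the second condition fails, then $k=\mathbb Q$, $r\geq 2$, and $\Pi(p(y))$ contains a further rational vector. For each such vector this is a condition of codimension $2r-2$.

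So the good points form the complement of countably many submanifolds of real codimension at least two. They are therefore connected and dense in $C$. By Theorem 2.1, and because $F$ is a closed union of leaves, $F$ meets them in a nonempty open and closed subset. Thus $C\subset F$. Since $\dim C>\dim L$, the leaf is not closed. ∎

*Proof of Corollary C.* By Torelli's theorem, $\mathcal C$ is not isotrivial. By [EFW, Theorem 1.5], the proper invariant subvarieties of $\mathcal C$ other than those with $r=1$ and $k=\mathbb Q$ lie in finitely many proper ones. When $r=1$ and $k=\mathbb Q$, the periods are discrete. ∎

## 3. Non-isotriviality is visible on cylinders

Let $y=(X,\omega)\in\widetilde{\mathcal N}$ be horizontally periodic. Denote its cylinders by $C_e$, their core curves by $\gamma_e$, and their moduli by $\mu_e$. Put $c_e=\omega(\gamma_e)$.

Let $\gamma_e^*\in H^1(\Sigma,Z;\mathbb Z)$ be the dual classes, with $\langle w,\gamma_e^*\rangle=w(\gamma_e)$. They form a basis of the classes vanishing on all horizontal saddle connections. For a real vector $m=(m_e)$, define an operator on relative and absolute cohomology by
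$$N_mw=\sum_e m_e\,w(\gamma_e)\,\gamma_e^*.$$
Shearing each $C_e$ by $m_e$ full turns adds $N_m[\omega]$ to the periods. For integral $m$, it only changes the marking, by a Dehn multitwist acting as $1+N_m$.

Two cylinders are in the same *class* if their core curves are proportional as functionals on $W$. Let $\mathfrak t=\{m:N_m[\omega]\in T\}$. The next lemma comes from [Wr2, MW]. We recall its proof.

**Lemma 3.1.** *The space $\mathfrak t$ is rational, contains $\mu$, and is the direct sum of its subspaces supported on single classes. For $m\in\mathfrak t$, the operator $N_m$ preserves $T$.*

*Proof.* We have $N_\mu[\omega]=\mathrm{Im}[\omega]\in T$. Pull back the finite map from $\mathcal N$ to the stratum to the torus of all shears of $y$. The component through $y$ is a compact manifold, immersed linearly in the torus with tangent space $\mathfrak t$. So $\mathfrak t$ is rational.

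Now vary $\mathrm{Re}[\omega]$ slightly in $T$. The space $\{(m_ec_e):m\in\mathfrak t\}$ does not change. The space $\mathfrak t$ varies continuously and stays rational, so it does not change either. Hence $\mathfrak t$ is stable under the diagonal matrices with entries $w(\gamma_e)/c_e$, for $w\in T$. Their joint eigenspaces correspond to the classes. Both remaining assertions follow. ∎

For each class $j$, choose an integral $m^j\in\mathfrak t$ that is positive on the class and zero elsewhere. Then $N_{m^j}|_W=v_j^2$ for some $v_j\in W$. The $v_j$ are pairwise nonproportional and span an isotropic subspace $A$.

Call $y$ *full* if $\dim A=r$. Full surfaces exist [Wr2, Theorem 1.10]. Call $y$ *regular* if it is full and $R$ vanishes on its horizontal saddle connections.

On $H^1(\Sigma;\mathbb R)$ define the symmetric form
$$Y(\phi,\phi')=\sum_e\mu_e\,\phi(\gamma_e)\phi'(\gamma_e),$$
which we identify with $N_\mu$. Since $\mathfrak t$ is rational, each $N_m$ with $m\in\mathfrak t$ preserves every conjugate of $W$. So $\mathcal W$ and its symplectic complement are $Y$-orthogonal.

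If $y$ is full, the kernel $\mathcal A$ of $Y|_{\mathcal W}$ is a rational Lagrangian. Indeed, it is the kernel of $\sum_jN_{m^j}$, which has square zero and has rank $r$ on each conjugate of $W$. Choose a rational Lagrangian complement $\mathcal A^*$. Then $\mathcal W^{1,0}$ is the graph of a symmetric period matrix $\tau:\mathcal A^*_{\mathbb C}\to\mathcal A_{\mathbb C}$, holomorphic on $\widetilde{\mathcal N}$.

For $\phi\in\mathcal A^*$, let $f\omega$ be the holomorphic form with class $\phi+\tau\phi$. The mean of $f$ on $C_e$ is $f_e=\phi(\gamma_e)/c_e$. The bilinear relations therefore give
$$\langle\phi,(\mathrm{Im}\,\tau)\phi\rangle-Y(\phi,\phi)=\sum_e\int_{C_e}|f-f_e|^2\,d\mathrm{Area}.\tag{1}$$

**Proposition 3.2.** *If $\mathcal N$ is not isotrivial, some regular surface satisfies one of the following.*

**(I)** *There are integral $m,m'\in\mathfrak t$, supported on one class $j$, such that $N_m|_W$ and $N_{m'}|_W$ generate a dense subgroup of $\mathbb Rv_j^2$.*

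**(II)** *We have $k=\mathbb Q$, and there are more than $r$ classes.*

*Proof.* Assume that both fail at every regular surface. Fix a full surface, let $Y_0$ be its form $Y|_{\mathcal W}$, and let $\widetilde L$ be its leaf in $\widetilde{\mathcal N}$.

*Step 1: the full points are open in $\widetilde L$, and $Y|_{\mathcal W}$ is locally constant on them.* Under a small Rel deformation the cylinders persist, and $\mathrm{Im}\,\omega$ remains exact near the old singular leaves. So the horizontal leaves remain compact, of bounded length, and the surface remains full. Only finitely many core curves and saddle connections occur locally. Hence $Y$ is continuous, and the nonregular points lie locally in finitely many real hyperplanes. It suffices to show that $Y|_{\mathcal W}$ has zero derivative at a regular point.

At such a point, take a rational $u\in R$ and write $u=N_m[\omega]$ with $m\in\mathfrak t$. Split $m=\sum m_{(j)}$ by classes. The absolute classes of the $N_{m_{(j)}}[\omega]$ are rational, lie in the lines $\mathbb Rv_j$, and sum to zero. If one were nonzero, (II) would hold by (F2). So each $N_{m_{(j)}}$ vanishes on $W$.

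Since (I) fails, the kernel of $m\mapsto N_m|_W$ on the part of $\mathfrak t$ supported on class $j$ is rational. Galois conjugation then gives $N_{m_{(j)}}|_{\mathcal W}=0$. Moving in direction $u$ does not change $\mu$, and moving in direction $iu$ changes it with velocity $m$. The claim follows, because rational vectors span $R$.

*Step 2: all points of $\widetilde L$ are full, with $Y|_{\mathcal W}=Y_0$.* We first bound the circumferences at any full point of $\widetilde L$ with $Y|_{\mathcal W}=Y_0$. Let $\pi$ be the symplectic projection onto $\mathcal W$. The kernel of $Y_0$ is rational, so the quadratic form $Y_0$ has a least positive value $\delta$ on the lattice $\pi H^1(\Sigma;\mathbb Z)$.

Let $\phi\in\mathcal W$ be integral. The numbers $\phi(\gamma_e)$ form an integral circulation on the graph dual to the core curves. Write it, without cancellation, as a sum of $n$ simple cycles. Then $n\ge\max_e|\phi(\gamma_e)|$. Each cycle is the circulation of an integral cohomology class $\zeta$, and
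$$Y(\phi,\zeta)\ \ge\ Y(\zeta,\zeta)\ \ge\ Y_0(\pi\zeta,\pi\zeta)\ \ge\ \delta.$$
The last inequality holds because $Y_0(\phi,\pi\zeta)=Y(\phi,\zeta)>0$. Summing over the cycles gives
$$|\phi(\gamma_e)|\le Y_0(\phi,\phi)/\delta.$$
The class $\mathrm{Re}\,p$ is a fixed linear combination of such $\phi$, so the $c_e$ are bounded.

Along a convergent sequence of these points, we may therefore assume that the core curves are fixed and the heights converge. No area is lost in the limit. The limit is horizontally periodic with $Y|_{\mathcal W}=Y_0$, and hence full. With Step 1, this proves Step 2.

*Step 3: $\tau$ is constant on $\widetilde L$.* Extend $\Psi$ to a proper algebraic map $\mathcal N^c\to\mathcal Y$, with $\mathcal N$ Zariski open in $\mathcal N^c$. Put $q=p(\widetilde L)$. The analytic space $\mathcal N^c\times_{\mathcal Y}\mathcal D_q$ is proper over Siegel space. The leaf $\widetilde L$ covers a connected component of the part lying over $\mathcal N$, and this part is smooth. The closure $\mathcal X$ of that component is therefore an irreducible analytic space, proper over Siegel space.

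By (1) and Step 2, $\mathrm{Im}\,\tau\ge Y_0>0$ on $\mathcal X$, as forms on $\mathcal A^*$. All singular values of $\tau$ are thus bounded below, and $|\det\tau|$ is a proper function on $\mathcal X$. So $1/\det\tau$ attains its maximum modulus and is constant. Then $\mathcal X$ is compact, and $\tau$ is constant.

Finally, small deformations of a full surface in the real directions $T$ are full. They form a maximal totally real submanifold. The derivative of $\tau$ along $R$ is holomorphic and vanishes there, so it vanishes everywhere. Thus $\mathcal N$ is isotrivial. ∎

## 4. Cutting along cylinders

Fix a regular surface $y_0$ given by Proposition 3.2, and keep its notation.

For a nonempty set $P$ of classes, consider the open set in $\widetilde{\mathcal N}$ where the curves in $P$ are core curves of cylinders, in any directions. Let $\Omega_P$ be its component through $y_0$. Let $G_P\subset G$ be the subgroup preserving $\Omega_P$ and each of these oriented curves.

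For $j\in P$ and $\mathrm{Im}\,t\ge0$, *grafting class $j$ by $t$* adds $tm^j_e\,\omega(\gamma_e)$ to the period across each $C_e$. This operation preserves $\Omega_P$, commutes with $G_P$, and multiplies $p$ by $1+tv_j^2$.

Replacing each cylinder in $P$ by two half-infinite cylinders gives a marked, possibly disconnected, differential with simple poles. Its periods lie in the complexification of $T_P$, the restriction of $T$ to the cut surface. Let $\mathcal B_P$ be the corresponding connected component of the space of marked differentials with periods in $(T_P)_{\mathbb C}$. We obtain a map
$$\mathrm{cut}_P:\Omega_P\to\mathcal B_P.$$
Regluing amounts to choosing the periods across the cylinders, subject only to positivity of their heights. This has two consequences.

- A point of $\Omega_P$ is determined by its cut and its periods. The fibers of $\mathrm{cut}_P$ are convex in period coordinates.
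- *Path lifting.* Take $y\in\Omega_P$, a path in $\mathcal B_P$ from $\mathrm{cut}_Py$, and a lift of its periods to a path in $T_{\mathbb C}$ from $\mathrm{Per}(y)$. After grafting every class in $P$ by $it$, for one sufficiently large $t$, these data come from a path in $\Omega_P$.

When $P$ consists of all classes, write $\Omega$ and $\mathcal B$. By regularity, $T_P=W/A$ in this case. So $a=p\bmod A$ is a local coordinate on $\mathcal B$. A *chart* is the preimage $\mathcal U\subset\Omega$ of a small ball in $\mathcal B$. Charts are preserved by grafting, and the fibers of $p$ in a chart are convex.

**Definition.** An additive subgroup $\mathcal S\subset\mathrm{Sym}^2A$, or a conjugate of one, *acts at* $x\in\widetilde{\mathcal N}$ if $x$ has a neighborhood with the following property. Any two of its points $y,y'$ with $p(y')=(1+s)p(y)$ for some $s\in\mathcal S$ project to the same leaf of $\mathcal N$.

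In case (I), a dense subgroup of $\mathbb Rv_j^2$ acts at $y_0$. Indeed, integral shears in $\mathfrak t$ preserve a chart and do not change the image in $\mathcal N$, and the fibers of $p$ in the chart are connected. For case (II) we need two more lemmas.

**Lemma 4.1.** *For $\xi\in\mathcal B_P$, the points of $\mathcal B_P$ that are isomorphic to $\xi$ as differentials with labelled zeros and poles form finitely many $G_P$-orbits.*

*Proof.* Reglue $\xi$ with parameters $z_e=\exp(2\pi i\cdot\text{complex modulus of }C_e)$. This gives a holomorphic map from a polydisc to the Hodge bundle over the moduli space of stable pointed curves. Pull back the normalized algebraic closure of $\mathcal N$. The result is an analytic space, finite over the polydisc.

Each $\xi'$ isomorphic to $\xi$ gives, through $\mathrm{cut}_P^{-1}(\xi')$, a connected component of the part where all $z_e\neq0$. By grafting, its closure meets the finite fiber over the origin. An analytic germ has finitely many irreducible components, so only finitely many components arise. Two points giving the same component differ by an element of $G$ preserving the labelled cylinders. Such an element lies in $G_P$. ∎

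**Lemma 4.2.** *The image of $a:\mathcal B\to(W/A)_{\mathbb C}$ contains a dense subset of $W/A$. Every point of $\Omega$ with real $a$ is regular, and its horizontal cylinders are exactly the $C_e$.*

*Proof.* If $\mathrm{Im}\,a$ avoids countably many hyperplanes, the cut surface has no horizontal saddle connection, and no $\omega(\gamma_e)$ is real. Every component has poles. So the surface is a finite union of infinite horizontal strips, and the saddle connections crossing the strips form a basis of relative homology [BS, §3]. By shearing the strips, we can change $\mathrm{Re}\,a$ arbitrarily within $\mathcal B$.

Choose any value of $\mathrm{Re}\,a$ off countably many hyperplanes. The same argument with vertical strips then changes $\mathrm{Im}\,a$ to zero.

When $a$ is real, all relative periods of the cut surface are real. On each component, $\mathrm{Im}\int\omega$ is then a function with a single critical level. The half-infinite cylinders fill the complement of that level. Regularity follows because $R$ lies in the span of the $\gamma_e^*$. ∎

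## 5. Large groups of holonomy

Throughout this section we assume (II) and $r\ge3$. Then $\mathcal W=W$ and $\mathcal A=A$. Write $A^*=\mathcal A^*$, and identify it with $W/A$.

**Proposition 5.1.** *There are a subspace $A_+\subset A$ of dimension at least three and a rational subspace $\mathfrak s$, with*
$$\mathrm{Sym}^2A_+\subset\mathfrak s\subset\mathrm{Sym}^2A,$$
*such that some lattice of rational points of $\mathfrak s$ acts at a point of $\widetilde{\mathcal N}$.*

### 5.1. An elliptic curve at the boundary

Let $H\subset A$ be a hyperplane spanned by some of the $v_j$, and put $P=\{j:v_j\in H\}$. Choose a nonzero $\phi\in A^*$ orthogonal to $H$, so that $H^\perp=\mathbb R\phi\oplus A$. The space $V=W/H$ is dual to $H^\perp$. The map $\bar p=p\bmod H$ descends to a submersion $\mathcal B_P\to V_{\mathbb C}$. We call the components of its fibers leaves.

For $\xi\in\mathcal B_P$, let $X_\xi$ be the nodal curve obtained by identifying paired poles. Its first cohomology consists of the classes on $\Sigma$ that vanish on the pinched curves, and it meets $W$ in $H^\perp$.

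The projection onto $W$ is a morphism of variations of Hodge structure, hence of limit mixed Hodge structures. So $H^\perp$ is a direct summand of the mixed Hodge structure $H^1(X_\xi)$. Its weight zero part is $H$. The plane $H^\perp/H$ defines an elliptic factor of the Jacobian of the normalization of $X_\xi$.

There is therefore a unique holomorphic form on the normalization whose class $\alpha(\xi)\in H^1(X_\xi;\mathbb C)$ lies in $\phi+A_{\mathbb C}$. This class is holomorphic in $\xi$, and the line it spans is $G_P$-equivariant. Define $M\subset H^\perp$ to be the real span of the real and imaginary parts of all the $\alpha(\xi)$, and put
$$A_+=M\cap A.$$

Take $y\in\Omega$ and graft each class $j$ by $t_j$. Put $z_j=e^{2\pi it_j}$. The period matrix has the standard expansion
$$\tau=\sum_jt_jv_j^2+h(z),\tag{2}$$
with $h$ holomorphic on the whole polydisc. To see this, note that for $w$ in a suitable lattice of $A^*$, the function $\exp(2\pi i\langle w,\tau w\rangle)$ is bounded and nonvanishing on the punctured polydisc. It is therefore a monomial times a unit.

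Letting $z_j\to0$ for $j\in P$, we find that $\alpha$ at the cut of the grafted surface is
$$\alpha=\phi+\sum_{j\notin P}t_j\langle\phi,v_j\rangle v_j+h(z)\big|_{z_P=0}\,\phi.\tag{3}$$

**Lemma 5.2.** *We can choose $H$ so that $\dim A_+\ge3$ and at least two of the $v_j$ lie outside $H$. Every $v_j$ outside $H$ lies in $A_+$.*

*Proof.* The last assertion follows on replacing $t_j$ by $t_j+1$ in (3). Taking imaginary parts and letting $z\to0$ then gives $(\mathrm{Im}\,h(0))\phi\in A_+$.

Take $y\in\Omega$ with real $a$. Let $E\in\mathrm{Sym}^2A$ be the limit of $\mathrm{Im}\,\tau-Y$ as all classes are grafted by $it$ and $t\to\infty$. It differs from $\mathrm{Im}\,h(0)$ by a combination of the $v_j^2$. Hence, for every choice of $H$,
$$E\phi\in A_+.\tag{4}$$

By (1), $E$ is positive semidefinite and $Ea=0$. Its kernel is exactly $\mathbb Ra$. Indeed, suppose the right side of (1) tends to zero for some vector in $A^*$. On a disc straddling a saddle connection between $C_e$ and $C_{e'}$, the holomorphic functions $f$ converge in $L^2$ to $f_e$ on one side and to $f_{e'}$ on the other. So $f_e=f_{e'}$. By connectedness all the $f_e$ agree, and the vector is proportional to $a$.

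Choose a basis $v_1,\dots,v_r$ of $A$ among the $v_j$, and a further vector $v_0$ among them. Rescale the basis to $u_1,\dots,u_r$ so that $v_0=\sum_{j\in J}u_j$, where $|J|\ge2$. Write $E$ and $a$ in the corresponding coordinates. By Lemma 4.2, we may take $a$ close to $(2,2,-1,0,\dots,0)$, with all coordinates nonzero.

For $i\in J$, let $H_i$ be spanned by the $u_j$ with $j\ne i$. Both $v_0$ and $v_i$ lie outside $H_i$. Suppose that $\dim A_+\le2$ for each of these hyperplanes. By (4), the $i$-th column of $E$ then lies in the span of $v_0$ and $u_i$, for every $i\in J$.

If $J\ne\{1,\dots,r\}$, this makes $E$ block diagonal. Each block has a kernel, since $Ea=0$. This contradicts $\dim\ker E=1$.

If $J=\{1,\dots,r\}$, symmetry shows that all off-diagonal entries equal one number $\lambda$. The equation $Ea=0$ gives
$$E_{ii}=-\lambda\sum_{j\ne i}a_j/a_i.$$
The sum is positive for $i=1$ and negative for $i=3$. But both $E_{11}$ and $E_{33}$ are positive. This is a contradiction. ∎

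Fix such an $H$, and renumber so that $v_0,v_1\notin H$. Put
$$\epsilon_j(a)=\langle a,v_j\rangle\langle\phi,v_j\rangle.$$
The class $\bar p$ is determined by $a$ and $\langle\phi,p\rangle$. Grafting class $j$ by $t$ fixes $a$ and adds $t\epsilon_j(a)$ to $\langle\phi,p\rangle$.

By Lemma 4.2, choose a chart $\mathcal U$, centered at a real value of $a$, such that $\epsilon_0(a)\epsilon_1(a)<0$ for all its real values of $a$. Grafting class $0$ or $1$ produces a point of $\mathcal U$ with real $\bar p$. So $V_0=V\cap\bar p(\mathcal U)$ is a nonempty open subset of $V$.

For $b\in V_0$, the set $\{y\in\mathcal U:\bar p(y)=b\}$ is convex. Let $B(b)$ be the leaf of $\mathcal B_P$ containing its cuts. **The elliptic factor is nonconstant on $B(b)$.** Indeed, graft classes $0$ and $1$ with $t_0\epsilon_0+t_1\epsilon_1=0$ and $t_0,t_1\to i\infty$. This preserves $b$, and the period $\langle\phi,\alpha\rangle$ is unbounded by (3).

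### 5.2. Monodromy of rational leaves

Let $M(b)\subset M$ be the real span of the real and imaginary parts of $\alpha$ on $B(b)$, and put $K(b)=M(b)\cap H$. The space $M(b)$ surjects onto $H^\perp/H$. The bilinear relation $\langle p,\phi+\tau\phi\rangle=0$ gives $M(b)\subset b^\perp$, where $b^\perp$ denotes the annihilator of $b$ in $H^\perp$.

Let $\Gamma_b\subset\mathrm{Sp}(W)$ be the image of the stabilizer of $B(b)$ in $G_P$. It fixes $H$ pointwise and preserves $M(b)$. Consequently
$$(g-1)H^\perp\subset M(b)\qquad(g\in\Gamma_b).\tag{5}$$
Let $U_b\subset\Gamma_b$ be the kernel of the action on $H^\perp/H$.

**Lemma 5.3.** *Let $b\in V_0$ be rational. Then $\Gamma_b$ acts absolutely irreducibly on $H^\perp/H$. The maps $(u-1)|_{H^\perp}$, for $u\in U_b$, span $\mathrm{Hom}(H^\perp/H,K(b))$.*

*Proof.* We first construct an algebraic family. The absolute periods of the cut surfaces in $B(b)$ lie in $\frac1d\mathbb Z$ for some integer $d$. On each component, integrate from a chosen zero to define the meromorphic function $\exp(2\pi id\int\omega)$. Its degree is constant on the leaf.

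The values of these functions at the zeros of $\omega$ vary in a coset of an algebraic subtorus, because $R$ is rational. Remove the locus where two generically distinct values coincide. Moving the branch values shows that, over the rest, the leaf is a connected covering space.

Let $\Delta$ be the stabilizer of $B(b)$ in the pure mapping class group of the cut surface. There are finitely many covers with given degree and branch values, so $\Delta$ has finitely many orbits on each fiber. By Lemma 4.1 and finiteness of automorphism groups, a torsion-free finite index subgroup of $\Delta$ is induced by elements of $G_P$. By Riemann's existence theorem, the quotient of our covering space by this subgroup is a smooth quasi-projective variety. It carries an algebraic family of curves with labelled poles.

On this variety, $H^\perp/H$ defines a non-isotrivial elliptic scheme. Its monodromy has finite index in $\mathrm{SL}_2(\mathbb Z)$, which proves the first assertion.

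The span of the maps $u-1$ is rational, is invariant under conjugation by $\Gamma_b$, and lies in $\mathrm{Hom}(H^\perp/H,K(b))$. By absolute irreducibility, it equals $\mathrm{Hom}(H^\perp/H,K')$ for a rational subspace $K'\subset K(b)$.

Let $\eta\in H_1(\Sigma;\mathbb Z)$ annihilate $K'$. Cutting $\eta$ at the nodes gives a chain on the normalization, whose boundary is a divisor supported at the poles. The Abel–Jacobi image of this divisor is an algebraic section of the elliptic scheme, with logarithm $\alpha(\eta)$.

The group $U_b$ fixes $\eta|_{H^\perp}$. So every loop acting trivially on the periods acts trivially on this logarithm. By (F4), the section is torsion. Thus $\alpha(\eta)=\alpha(\eta')$ identically on $B(b)$, for a rational cycle $\eta'$ disjoint from the pinched curves.

Now $\eta-\eta'$ annihilates $M(b)$, and $\eta'$ annihilates $H$. Hence $\eta$ annihilates $K(b)$. It follows that $K'=K(b)$. ∎

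The group $U_b$ is unipotent and integral. Let $\mathfrak u_b\subset H\cdot H^\perp$ be the Lie algebra of its Zariski closure. It is rational, and by Malcev's theorem every rational element has a positive multiple whose exponential lies in $U_b$.

**Lemma 5.4.** *For rational $b\in V_0$, we have $K(b)\cdot M(b)\subset\mathfrak u_b$.*

*Proof.* Write $K=K(b)$. By Lemma 5.3, the image of $\mathfrak u_b$ modulo $\mathrm{Sym}^2H$ is $K\otimes(H^\perp/H)$. By (5), the spaces $(\mathrm{Ad}\,g-1)\mathfrak u_b$, for $g\in\Gamma_b$, lie in $K\cdot M(b)$. By irreducibility, their sum still surjects onto $K\otimes(H^\perp/H)$.

For $\kappa,\kappa'\in K$ and $w,w'\in H^\perp$, the bracket $[\kappa w,\kappa'w']$ is a fixed nonzero multiple of $\langle w,w'\rangle\kappa\kappa'$. So $\mathfrak u_b$ also contains $\mathrm{Sym}^2K$. This is the kernel of $K\cdot M(b)\to K\otimes(H^\perp/H)$, and the lemma follows. ∎

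### 5.3. Most leaves have the largest possible span

**Lemma 5.5.** *For $b$ in a dense open subset of $V_0$, we have $M(b)=M\cap b^\perp$.*

*Proof.* Finitely many points of $B(b)$ suffice to span $M(b)$, and they can be followed to nearby leaves. So $\dim M(b)$ is lower semicontinuous. On a dense open set it is locally constant and $M(b)$ varies smoothly. We work on a small ball in that set.

The derivative of $M(b)$ is a bilinear map
$$V\times M(b)\to H^\perp/M(b).$$
For $g\in\Gamma_b$ and $b'$ near $b$, we have $M(gb')=gM(b')$, since paths in a leaf persist in nearby leaves. By (5), $\Gamma_b$ acts trivially on the target. So each coordinate of the derivative is an invariant bilinear form, or equivalently an equivariant map $M(b)\to V^*=H^\perp$.

Suppose $b$ is rational. Such a map sends $K(b)$ into the space of fixed vectors, which is $H$. It therefore induces a scalar $c$ on $H^\perp/H$. Subtracting $c$ times the inclusion gives an equivariant map into the trivial representation $H$. This map vanishes, because the spaces $(g-1)M(b)$ span $M(b)$ by Lemma 5.3.

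Hence there is a vector $\lambda(b)\in H^\perp$ such that every smooth section $m$ of $M(b)$ satisfies
$$dm\equiv\theta_m\,\lambda\pmod{M(b)},\qquad\theta_m=\langle db,m\rangle.\tag{6}$$
By density of the rational points, (6) holds throughout the ball, with $\lambda$ smooth. Differentiating $\langle b,m\rangle=0$ gives $\langle b,\lambda\rangle=-1$.

Put $M^+=M(b)\oplus\mathbb R\lambda$. The exterior derivative of (6) gives $\theta_m\wedge d\lambda\equiv0$ modulo $M^+$. The forms $\theta_m$ span a space of dimension $\dim M(b)\ge2$. So $d\lambda\equiv0$ modulo $M^+$, and $M^+$ is constant.

Thus $\alpha$ takes values in $M^+_{\mathbb C}$ on a nonempty open part of $\bar p^{-1}(V)$. By the identity theorem, it does so on all of $\mathcal B_P$. Hence $M\subset M^+$, and $M\cap b^\perp\subset M^+\cap b^\perp=M(b)$. ∎

### 5.4. Proof of Proposition 5.1

Put $Q=p(\mathcal U)$. For $q\in Q$, let $\mathcal L(q)$ be the component of $p^{-1}(q)\cap\Omega_P$ containing $p^{-1}(q)\cap\mathcal U$. Say that a rational $s\in\mathrm{Sym}^2A$ is *realized at $q$* if, for all $q'$ near $q$,
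$$(1+s)q'\in Q\quad\text{and}\quad\mathcal L((1+s)q')\text{ is a }G_P\text{-translate of }\mathcal L(q').$$
This is an open condition on $q$. It has three further properties.

**(a)** Every $v_j^2$ is realized everywhere, by a Dehn multitwist.

**(b)** If $s$ is realized at $q$, it is realized at $(1+tv_j^2)q$ whenever $t\in\mathbb Z$, and also whenever $j\in P$ and $\mathrm{Im}\,t\ge0$. This holds because $1+s$ commutes with $1+tv_j^2$. In the first case use (a). In the second, use that grafting is defined on all of $\Omega_P$ and commutes with $G_P$.

**(c)** Suppose that $b=q\bmod H$ is real, $s\in\mathrm{Sym}^2(A\cap b^\perp)$, and $1+s\in\Gamma_b$. Then $s$ is realized at a point obtained from $q$ by grafting along $P$.

To prove (c), take $y\in\mathcal U$ with $p(y)=q$, and take $g\in G_P$ preserving $B(b)$ and inducing $1+s$. Since $sq=0$, we have $p(gy)=q$. Join the cuts of $y$ and $gy$ inside $B(b)$. Lift the periods of this path to a path from $\mathrm{Per}(y)$ to $\mathrm{Per}(gy)$ with constant absolute part. This is possible because $R$ surjects onto $\ker(T_P\to V)$. By path lifting, a graft $y'$ of $y$ is joined to $gy'$ in a fiber of $p$ in $\Omega_P$. The path persists in nearby fibers, which proves (c).

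*Finding $\mathfrak s$.* Let $Q_{\mathbb R}$ be the set of $q\in Q$ that are real modulo $H$. Choose $q_1\in Q_{\mathbb R}$ where the span $\mathfrak s$ of the realized elements has maximal dimension. By openness and (b), this span equals $\mathfrak s$ at all nearby points of $Q_{\mathbb R}$, and at all their grafts along $P$.

By (c), it follows that
$$\mathfrak u_b\cap\mathrm{Sym}^2(A\cap b^\perp)\subset\mathfrak s$$
for all rational $b$ in a nonempty open subset of $V_0$. Lemmas 5.4 and 5.5 now give
$$(A_+\cap H\cap b^\perp)\cdot(A_+\cap b^\perp)\subset\mathfrak s\tag{7}$$
for a dense set of these $b$. By continuity, (7) holds on a nonempty open set.

Since $\dim A_+\ge3$, for $b$ in that set there are independent vectors $\kappa\in A_+\cap H$ and $w\in A_+$ annihilated by $b$. Every nearby pair is annihilated by a nearby $b$. So $\kappa w\in\mathfrak s$ for an open set of pairs, and therefore $(A_+\cap H)\cdot A_+\subset\mathfrak s$. We also have $v_1^2\in\mathfrak s$ and $A_+=(A_+\cap H)\oplus\mathbb Rv_1$. Hence $\mathrm{Sym}^2A_+\subset\mathfrak s$.

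*Passing from generators to a group.* Choose $q_*\in Q_{\mathbb R}$ near $q_1$ with $\epsilon_0(a)/\epsilon_1(a)$ irrational. Let $s_1,\dots,s_d$ be a basis of $\mathfrak s$ realized at $q_*$. Real grafting shows that $q_*+A\subset Q$.

The subset of $q_*+A$ where all the $s_l$ are realized is open and nonempty. By (b), it is invariant under translation by
$$H+\mathbb Z\,v_0^2q_*+\mathbb Z\,v_1^2q_*.$$
This group is dense in $A$. So the $s_l$ are realized on all of $q_*+A$.

Let $s=\sum n_ls_l$ with $n\in\mathbb Z^d$, and suppose that $q$ and $q+sq$ are both close to $q_*$. Choose a lattice path from $0$ to $n$ within sup-distance one of the straight segment. Its vertices give points
$$q+\theta\,sq+\sum_l\delta_l\,s_lq,\qquad0\le\theta\le1,\quad|\delta_l|\le1.$$
Uniformly in $n$, these points are close to the compact subset $q_*+\sum_l[-1,1]s_lq_*$ of $q_*+A$. So every step of the path is realized. The lattice $\bigoplus_l\mathbb Zs_l$ therefore acts at every point of $\mathcal U$ above $q_*$. ∎

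## 6. Proof of Theorem 2.1

Let $x$ be generic. Write $q=p(x)$, $\Pi=\Pi(q)$ and $\Pi_0=\Pi_0(q)$. The assertion is equivariant under $\mathrm{GL}_2^+(\mathbb R)$, so we may move $x$ into any prescribed nonempty open subset of $\mathcal N$.

**Lemma 6.1.** *If $\mathcal S$ acts at $x$, then $g\mathcal Sg^{-1}$ acts at $x$ for a set of $g\in G$ that is Zariski dense in $\mathrm{Sp}(W)$.*

*Proof.* For a neighborhood $U$ of $x$, let $\mathrm{Ret}(U)$ be the set of $g\in G$ such that the orbit of $x$ meets $gU$. The set where a given group acts is open and $\mathrm{GL}_2^+(\mathbb R)$-invariant. So it suffices to show that $\mathrm{Ret}(U)$ is Zariski dense for every $U$.

By Noetherianity, its Zariski closure $\mathbf Z$ is independent of $U$ once $U$ is small. Fix such a $U$. If $g\in\mathrm{Ret}(U)$, some element of $\mathrm{GL}_2^+(\mathbb R)$ maps a smaller neighborhood $U'$ of $x$ into $gU$. Then $\mathrm{Ret}(U')g\subset\mathrm{Ret}(U)$. Thus $\mathbf Z$ is a Zariski closed submonoid of $\mathrm{Sp}(W)$, and hence a group.

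Put $U^+=\mathrm{GL}_2^+(\mathbb R)U$. If $gU^+$ meets $g'U^+$, genericity gives $g''\in G$ such that $g''x$ lies in both. Then $g''^{-1}g$ and $g''^{-1}g'$ lie in $\mathrm{Ret}(U)$, so $g\mathbf Z=g'\mathbf Z$.

By (F1), $GU^+$ is the complement of a proper analytic subset of $\widetilde{\mathcal N}$, so it is connected. Hence the image of $G$ lies in $\mathbf Z$. Now apply (F3). ∎

The next lemma is a version of the computation in [Ka, CDF].

**Lemma 6.2.** *Suppose $k=\mathbb Q$ and $r\ge2$. Every rational Lie subalgebra $\mathfrak l\subset\mathfrak{sp}(W)$ containing $\mathrm{Sym}^2\Pi^\perp$ contains $\mathrm{Sym}^2\Pi_0^\perp$, the Lie algebra of the pointwise stabilizer of $\Pi_0$.*

*Proof.* The group $\mathrm{Sp}(\Pi)\times\mathrm{Sp}(\Pi^\perp)$ is not defined over $\mathbb Q$. Otherwise its orbit in $\Gamma_{\mathbb Z}\backslash\mathrm{Sp}(W)$ would be closed. Then $\Gamma_{\mathbb Z}\,\mathrm{SL}_2(\mathbb R)\,q$ would be a proper closed subset of the area hypersurface, with empty interior. This contradicts genericity. In particular, $\Pi$ is not rational.

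Decomposing $\mathfrak l$ under $\mathrm{Sym}^2\Pi^\perp$ gives
$$\mathfrak l=\mathrm{Sym}^2\Pi^\perp\oplus(\Pi_1\cdot\Pi^\perp)\oplus\mathfrak c,$$
where $\Pi_1\subset\Pi$, and $\mathfrak c\subset\mathrm{Sym}^2\Pi$ preserves $\Pi_1$ and contains $\mathrm{Sym}^2\Pi_1$.

If $\Pi_1=\Pi$, then $\mathfrak l=\mathfrak{sp}(W)$. If $\Pi_1$ is a line, the center of the nilradical of $\mathfrak l$ is $\mathrm{Sym}^2\Pi_1$. So $\Pi_1$ is rational and equals $\Pi_0$, and the conclusion holds.

If $\Pi_1=0$, the Galois conjugates of $\mathrm{Sym}^2\Pi^\perp$ are simple ideals of $\mathfrak l_{\mathbb C}$. So either this ideal is rational, or its only other conjugate is $\mathrm{Sym}^2\Pi$. Both possibilities contradict the first paragraph. ∎

By Proposition 3.2, three cases remain. In the first two, choose a small foliation box around $x$, and let $F_0$ be the image under $p$ of its intersection with $F$. This set is closed near $q$. It suffices to show that it contains a neighborhood of $q$ in $\mathcal O(q)$.

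### Case (I)

We may assume that a dense subgroup of some line $\mathbb Rv^2$ acts at $x$. By Lemma 6.1, so do dense subgroups of finitely many lines $\mathbb R(gv)^2$ that span $\mathfrak{sp}(W)$. Near $q$, the closed set $F_0$ is locally invariant under the corresponding one-parameter groups. It therefore contains a neighborhood of $q$ in $\mathrm{Sp}(W)q$.

### Case (II), with $r\ge3$

We may assume that the lattice $\mathcal S\subset\mathfrak s$ of Proposition 5.1 acts at $x$. Fix a three-dimensional subspace $A_3\subset A_+$. Consider those $g$ from Lemma 6.1 for which $gA_3$ is transverse to $\Pi^\perp$. They are still Zariski dense.

For $q'$ near $q$, the intersection $gA_3\cap\Pi(q')^\perp$ is a line, spanned by a vector $\kappa_g(q')$ that is real-analytic in $q'$. Let $\mathfrak h_g(q')\subset g\mathfrak sg^{-1}$ be the smallest rational subspace containing $\kappa_g(q')^2$.

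By Kronecker's theorem, the closure of $g\mathcal Sg^{-1}+\mathbb R\kappa_g(q')^2$ contains $\mathfrak h_g(q')$. Since $\kappa_g(q')^2q'=0$, we obtain
$$q'\in F_0,\quad\zeta\in\mathfrak h_g(q')\quad\Longrightarrow\quad(\exp\zeta)q'\in F_0,\tag{8}$$
provided both points lie in a neighborhood of $q$ that depends only on $g$.

Let $\mathfrak l$ be the Lie algebra generated by all the $\mathfrak h_g(q)$. It is rational. The rational map $g\mapsto gA_3\cap\Pi^\perp$ is equivariant under $\mathrm{Sp}(\Pi^\perp)$, so the lines $\mathbb R\kappa_g(q)$ are Zariski dense in $\mathbb P(\Pi^\perp)$. Hence $\mathfrak l\supset\mathrm{Sym}^2\Pi^\perp$. Lemma 6.2 gives $\mathfrak l\supset\mathrm{Sym}^2\Pi_0^\perp$.

By Chow's theorem, there are $\zeta_1,\dots,\zeta_n$, with $\zeta_j\in\mathfrak h_{g_j}(q)$, having the following property. For every $\varepsilon>0$, the products
$$\exp(t_n\zeta_n)\cdots\exp(t_1\zeta_1),\qquad|t_j|<\varepsilon,$$
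cover a neighborhood of the identity in the connected group with Lie algebra $\mathfrak l$. Fix a small $\varepsilon$. We show by induction on $j$ that
$$\Phi_j(t)=\exp(t_j\zeta_j)\cdots\exp(t_1\zeta_1)q\in F_0.$$

A rational subspace contains $\kappa_{g_{j+1}}(\Phi_j(t))^2$ either for all $t$, including $t=0$, or only on a proper analytic subset. There are countably many rational subspaces. So, for a dense set of $t$,
$$\mathfrak h_{g_{j+1}}(\Phi_j(t))\supset\mathfrak h_{g_{j+1}}(q)\ni\zeta_{j+1}.$$
For these $t$, (8) gives $\Phi_{j+1}(t)\in F_0$. By closedness this holds for all $t$. Thus $F_0$ contains a neighborhood of $q$ in $\mathcal O(q)$.

### Case (II), with $r=2$

Here we adapt the transfer argument of [Mc, CDF]. The variety $\mathcal Y$ has dimension five, and $\mathcal D_q$ is a copy of the upper half-plane. The map $p$ has rank four and $\mathcal N$ is not isotrivial, so $\Psi$ is dominant. Over a dense Zariski open set $\mathcal Y^\circ$, it is a locally trivial topological fibration [Ve], and its fibers have finitely many components. We may assume $\Psi(x)\in\mathcal Y^\circ$.

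The part of $\mathcal D_q$ above $\mathcal Y^\circ$ is the complement of a discrete set, so it is connected. Paths in it lift to paths in the leaf $L$ of $x$. Hence $\Psi(L)$ contains its whole image.

By Ratner's theorem [Ra] and [Sh, Proposition 3.2], the closure of $\Gamma_{\mathbb Z}\,\mathrm{Sp}(\Pi^\perp)$ in $\mathrm{Sp}(W)$ is the product of $\Gamma_{\mathbb Z}$ with a connected group whose Lie algebra is rational. Lemma 6.2 then gives
$$\overline{\Gamma_{\mathbb Z}q}=\Gamma_{\mathbb Z}\mathcal O(q).$$
This set is a closed submanifold with $\mathcal O(q)$ as a component. Let $\mathcal Z\subset\mathcal Y$ be the corresponding closed suborbifold. Then $\Psi(L)\subset\mathcal Z$, and $\Psi(L)\cap\mathcal Y^\circ$ is dense in $\mathcal Z\cap\mathcal Y^\circ$.

Trivialize $\Psi$ over a small neighborhood $B$ of $\Psi(x)$ as $\bigsqcup_iB\times F_i$, where the $F_i$ are the components of the fiber. Each $\{z\}\times F_i$ lies in one leaf. The finitely many closed sets
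$$\{z\in B:\ \{z\}\times F_i\subset\overline L\}$$
therefore cover $B\cap\mathcal Z$. One of them has nonempty interior in $\mathcal Z$.

So $\overline L$ has nonempty interior in $\Psi^{-1}(\mathcal Z)$. This interior is a union of leaves and meets $L$, so it contains $x$. This completes the proof of Theorem 2.1, and hence of Theorems A and B. ∎
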